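\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\U{{\bf U}}
\def\I{\sqrt{-1}}
\def\Sp{{\rm Sp}}
\def\diag{{\rm diag}}
\def\cH{{\cal H}}
\def\cB{{\cal B}}
\def\cF{{\cal F}}
\def\cP{{\cal P}}
\def\ep{\epsilon}

\title{Sharp pinching thresholds for the stability of closed characteristics\\ on compact convex hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it For every $n\ge2$ and $\delta>1$ we determine the least number of elliptic, and the least number of non-hyperbolic, closed characteristics on a $C^2$ compact convex hypersurface in $\R^{2n}$ which is $(r,R)$-pinched with $R/r\le\delta$. These numbers are $2$ and $2[\frac n2]$ for $\delta\le\sqrt{3/2}$, they are $1$ and $[\frac n2]$ for $\sqrt{3/2}<\delta\le\sqrt2$, and both vanish for $\delta>\sqrt2$. In particular, Ekeland's conjecture that every compact convex hypersurface carries an elliptic closed characteristic is false in the class $C^2$, in every dimension.}
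\end{abstract}

{\bf Running title}: Sharp pinching thresholds

\section{Introduction and main results}

Let $n\ge2$. Following \cite{LoZ}, we write $\cH(2n)$ for the set of compact $C^2$ hypersurfaces $\Sigma\subset\R^{2n}$ which have non-vanishing Gaussian curvature and bound a convex body with the origin in its interior. Let $j$ be the gauge function of this body and put $H=j^2$. A {\it closed characteristic} on $\Sigma$ is a solution $(\tau,y)$, with $\tau>0$, of
\begin{equation}\label{1.1}
\dot y=JH'(y),\qquad y(\R)\subset\Sigma,\qquad y(\tau)=y(0),
\end{equation}
where $J$ is the standard symplectic matrix. With this parametrization $\tau$ equals the action $\frac12\int_0^\tau Jy\cdot\dot y\,dt$. The closed characteristic is {\it prime} if $\tau$ is its minimal period. Closed characteristics with different images are {\it geometrically distinct}, and all our counts refer to geometrically distinct ones.

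Let $\gamma_y:[0,\tau]\to\Sp(2n)$ be the fundamental solution of $\dot z=JH''(y(t))z$. The eigenvalues of $\gamma_y(\tau)$ are the {\it Floquet multipliers}. They consist of $1,1$ and the eigenvalues of the linearized Poincar\'e map. The {\it elliptic height} $e(y)$ is the number of multipliers on the unit circle $\U$, counted with algebraic multiplicity. It does not change under iteration. We call $y$ {\it hyperbolic} if $e(y)=2$, {\it elliptic} if $e(y)=2n$, and {\it strictly elliptic} if it is elliptic and its multipliers other than $1$ are Krein-definite. Finally, $\Sigma$ is {\it $(r,R)$-pinched} if
\begin{equation}\label{1.2}
R^{-2}|v|^2\le\tfrac12H''(x)v\cdot v\le r^{-2}|v|^2,\qquad\forall x\in\Sigma,\ v\in\R^{2n}.
\end{equation}

For the multiplicity problem see \cite{EkL}, \cite{EkH}, \cite{LoZ}, \cite{CGG1}. The study of stability began with \cite{Eke1} of 1986, where Ekeland found a strictly elliptic closed characteristic when $R/r<\sqrt2$. He then conjectured in \cite{Eke2} that an elliptic closed characteristic always exists. The conjecture is stated for $C^2$ hypersurfaces as Conjecture 1 of \cite{LiO}, and it is described as open, even in $\R^4$, in \cite{CGG2} of 2026. It was confirmed for $\Sigma=-\Sigma$ by Dell'Antonio, D'Onofrio and Ekeland in \cite{DDE} of 1992; see also \cite{AbM}. When there are only finitely many closed characteristics, Long and Zhu \cite{LoZ} found one elliptic one and Hu and Ou \cite{HuO} found two. Recent refinements are given in \cite{LiO} and \cite{CGG2}.

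The work closest to ours is \cite{Wan} of 2008. There Wang proved that a $C^3$ hypersurface with $R/r<\sqrt{3/2}$ carries two strictly elliptic and $2[\frac{n+2}4]$ non-hyperbolic closed characteristics. Further stability results under pinching conditions were obtained by H.~Liu in \cite{Liu} of 2011.

In this article we find the optimal form of the theorems of Ekeland and Wang. Let ${\cal E}_n(\delta)$ and ${\cal N}_n(\delta)$ be the least numbers of elliptic and of non-hyperbolic closed characteristics, respectively, among all $\Sigma\in\cH(2n)$ which are $(r,R)$-pinched with $R/r\le\delta$.

\begin{theorem}\label{T1}
For every $n\ge2$,
\[
\big({\cal E}_n(\delta),\,{\cal N}_n(\delta)\big)=
\begin{cases}
(2,\ 2[\frac n2])&\text{if }\ 1<\delta\le\sqrt{3/2},\\[2pt]
(1,\ [\frac n2])&\text{if }\ \sqrt{3/2}<\delta\le\sqrt2,\\[2pt]
(0,\ 0)&\text{if }\ \delta>\sqrt2.
\end{cases}
\]
\end{theorem}

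This is a consequence of the next two theorems, which also identify the optimal elliptic heights.

\begin{theorem}\label{T2}
Let $\Sigma\in\cH(2n)$ be $(r,R)$-pinched with $R/r\le\sqrt2$. Put $n_*=n$ if $R/r\le\sqrt{3/2}$, and $n_*=[\frac n2]$ otherwise. Then there are closed characteristics $y_1,\dots,y_{n_*}$ on $\Sigma$ with
\begin{equation}\label{1.3}
e(y_k)\ge2+2|n+1-2k|.
\end{equation}
They are geometrically distinct unless $\Sigma$ carries infinitely many non-hyperbolic closed characteristics. If $R/r\le\sqrt{3/2}$, then $\Sigma$ carries two elliptic closed characteristics, and these can be taken strictly elliptic if $R/r<\sqrt{3/2}$.
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge2$. In each of the following cases there is an $(r,R)$-pinched $\Sigma\in\cH(2n)$ with $R/r<\delta$ which has the stated property.
\begin{itemize}
\item[(i)] $\delta>1$: there are prime closed characteristics $y_1,\dots,y_n$ with equality in \eqref{1.3}, and all others are hyperbolic.
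\item[(ii)] $\delta>\sqrt{3/2}$: there are prime closed characteristics $y_1,\dots,y_{[n/2]}$ with equality in \eqref{1.3}, and all others are hyperbolic.
\item[(iii)] $\delta>\sqrt2$: every closed characteristic on $\Sigma$ is hyperbolic.
\end{itemize}
\end{theorem}

Theorem \ref{T2} contains both theorems of \cite{Wan}, includes the borderline ratio, and gives a larger count for every $n\ge4$. It is proved by index comparison, as in \cite{BTZ}, \cite{Eke1} and \cite{Wan}. We have not been able to compare it with the precise statements of \cite{Liu}, and the lower bounds may overlap with those.

The main new result is Theorem \ref{T3}, which makes Theorem \ref{T1} exact. Part (iii) disproves Ekeland's conjecture in $\cH(2n)$. We stress that the examples are only shown to be $C^2$. Whether the conjecture holds for $C^3$ or smooth hypersurfaces is not decided here. In the smooth class we obtain the same examples up to any prescribed bound on the action; see Remark \ref{R}.

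The examples are modifications of an irrational ellipsoid near its $n$ closed characteristics. We make a periodic orbit hyperbolic by deforming its linearized system along a path which avoids the multiplier $1$. This creates new orbits, but only of at least twice the period. For an orbit of period $q$ the deformation costs $O(1/q)$ in the $C^2$-norm, so the process can be repeated forever and converges. The finitely many large deformations are kept between two fixed hyperbolic systems, and this gives the sharp constants.

Several ideas come from $C^1$ dynamics. Lemma \ref{surgery} is a Hamiltonian relative of Franks' lemma \cite{Fra} and of its isotopic versions in \cite{Gou} and \cite{BoS}. Lemma \ref{long} combines Krein's theory with block-triangular perturbations of long cocycles, as in \cite{BoB}. Removing unwanted orbits by infinitely many period doublings goes back to Bowen and Franks \cite{BoF}.

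We identify $\R^{2m}$ with $\C^m$ so that $J$ is multiplication by $\I$, and we write $S^1=\R/\Z$. The integer part of $a$ is $[a]$. For symmetric matrix functions, $B<B'$ means that $B'-B$ is everywhere positive definite, and $\|B\|$ is the supremum of the operator norm.

\section{Critical point theory for closed characteristics}

This section collects the variational facts needed for Theorem \ref{T2}. Fix $\alpha\in(1,2)$, let $H_\alpha^*$ be the Fenchel transform of $j^\alpha$, and consider the Clarke--Ekeland functional
\[
\Phi(u)=\int_0^1\Big(\tfrac12Ju\cdot Mu+H_\alpha^*(-Ju)\Big)dt
\]
on the functions $u\in L^{\alpha/(\alpha-1)}(S^1,\R^{2n})$ of mean zero. Here $Mu$ is the primitive of $u$ with mean zero. The non-zero critical $S^1$-orbits of $\Phi$ correspond to the closed characteristics $(\tau,y)$, iterates included. The critical value is a strictly increasing function of $\tau$, and this function does not depend on $\Sigma$.

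Let $i(u)$ and $\nu(u)$ be the Ekeland index and nullity of a critical point. They are related to the Maslov-type index of $\gamma_y$ by
\begin{equation}\label{2.1}
i_1(\gamma_y)=i(u)+n,\qquad\nu_1(\gamma_y)=\nu(u)+1.
\end{equation}
See Lemmas 1.1--1.3 of \cite{LoZ} and Proposition I.7.5 of \cite{Eke2}. The term $+1$ appears because $\gamma_y$ is defined with the Hamiltonian of degree two.

Let $c_k$ be the infimum of the levels $c<0$ for which $\{\Phi\le c\}$ has Fadell--Rabinowitz index at least $k$.

\begin{proposition}[\cite{EkH}; Section V.3 of \cite{Eke2}]\label{EH}
The numbers $\min\Phi=c_1\le c_2\le\cdots<0$ are critical values. The critical set at level $c_k$ is compact, and it has Fadell--Rabinowitz index at least $2$ if $c_k=c_{k+1}$. It contains a point $u$ with
\[
i(u)\le2k-2\le i(u)+\nu(u)-1.
\]
\end{proposition}

Denote by $T_k=T_k(\Sigma)$ the action corresponding to $c_k$. Thus $T_1$ is the least action of a closed characteristic. The numbers $T_k$ are monotone under inclusion of convex bodies and are homogeneous of degree two under dilations. Hence they depend continuously on $\Sigma$. On the sphere of radius $r$ we have $T_1=\dots=T_n=\pi r^2$. Taking $v=x$ in \eqref{1.2} gives $r\le|x|\le R$ on $\Sigma$. As in \cite{EkL}, it follows that
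\begin{equation}\label{2.2}
\pi r^2\le T_1\le\dots\le T_n\le\pi R^2.
\end{equation}
In particular, a closed characteristic of action less than $2\pi r^2$ is prime.

\begin{lemma}\label{LS}
If $T_k=T_{k+1}$, then infinitely many non-hyperbolic closed characteristics have action $T_k$.
\end{lemma}

\begin{proof}
Let $K$ be the critical set at level $c_k$. Hyperbolic closed characteristics are isolated points of the compact metric space $K/S^1$. If the lemma fails, then $K/S^1$ is countable, and hence totally disconnected. Every orbit in $K$ has an invariant neighborhood of index $1$. We can therefore partition $K$ into finitely many invariant open and closed subsets of index $1$. Then $K$ has index $1$, contrary to Proposition \ref{EH}.
\end{proof}

\section{Index theory for linear Hamiltonian systems}

In this section we recall the Maslov-type index and then prove the deformation lemmas on which the examples rest. For a continuous symmetric matrix function $B$ on $[0,T]$, let $\gamma_B$ be the fundamental solution of
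\begin{equation}\label{3.1}
\dot z=2\pi JB(t)z,\qquad z\in\R^{2m}.
\end{equation}
For $\omega\in\U$ let $i_\omega(B)$ be the $\omega$-index of $\gamma_B$, and let $\nu_\omega(B)=\dim_\C\ker(\gamma_B(T)-\omega I)$. We use the following standard properties; see \cite{Lon}.
\begin{itemize}
\item[(P1)] If $B<B'$, then $i_\omega(B)+\nu_\omega(B)\le i_\omega(B')$.
\item[(P2)] The function $i_\omega$ is lower semicontinuous in $B$, and $i_\omega+\nu_\omega$ is upper semicontinuous. Both are additive under direct sums.
\item[(P3)] Let $B=bI$ on $\R^2$. Then $i_1=2[bT]+1$ if $bT\notin\Z$, and $(i_{-1},\nu_{-1})=(2,0)$ if $\frac12<bT<\frac32$.
\item[(P4)] The mean index is continuous in $B$ and additive, and it equals $2bT$ for $B=bI$ on $\R^2$. It equals $i_1(B)$ if $\gamma_B(T)$ has no eigenvalue on $\U$.
\end{itemize}

\begin{lemma}\label{height}
Let $e$ be the number of eigenvalues of $\gamma_B(T)$ on $\U$, counted with algebraic multiplicity. Then
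\[
i_{-1}-i_1\le e/2,\qquad(i_1+\nu_1)-(i_{-1}+\nu_{-1})\le e/2.
\]
If one of the left sides is at least $m$, then $e=2m$ and all eigenvalues other than $1$ are Krein-definite.
\end{lemma}

\begin{proof}
Let $S^\pm(\omega)$ be the splitting numbers and $(p_\omega,q_\omega)$ the Krein type numbers of $\gamma_B(T)$. By Section 9.1 of \cite{Lon} we have $S^+(\omega)-S^-(\omega)=p_\omega-q_\omega$. For $\omega=\pm1$ we have $p_\omega=q_\omega$, and both $S^\pm(\omega)$ and $\nu_\omega-S^\pm(\omega)$ lie in $[0,p_\omega]$. With sums taken over the open upper half circle,
\begin{align*}
i_{-1}-i_1&=S^+(1)+\sum(p_\omega-q_\omega)-S^-(-1)\le p_1+\sum(p_\omega-q_\omega),\\
(i_1+\nu_1)-(i_{-1}+\nu_{-1})&=(\nu_1-S^+(1))+\sum(q_\omega-p_\omega)-(\nu_{-1}-S^-(-1))\le p_1+\sum(q_\omega-p_\omega).
\end{align*}
Since $e/2=p_1+p_{-1}+\sum(p_\omega+q_\omega)\le m$, the inequalities follow. If a left side is at least $m$, then $e=2m$ and $p_{-1}=0$, and either all $q_\omega$ or all $p_\omega$ in the sum vanish.
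\end{proof}

For an integer $q\ge1$ let $\cB_q$ be the space of smooth $q$-periodic symmetric matrix functions. For $B\in\cB_q$ we take $T=q$, write $(i,\nu)=(i_1,\nu_1)$, and call the eigenvalues of $\gamma_B(q)$ the multipliers of $B$. We say that $B$ is {\it non-degenerate} if $\nu(B)=0$, and {\it hyperbolic} if it has no multiplier on $\U$. The paths constructed below lie in $C^0$-open subsets of $\cB_q$. They can therefore be taken polygonal, and after reparametrization they are smooth in both variables.

\begin{lemma}\label{connect}
Let $B^\pm\in\cB_q$, and let $B_0,B_1$ be non-degenerate elements of ${\cal I}=\{B\in\cB_q\mid B^-<B<B^+\}$ with the same index $\mu$. Then $B_0$ and $B_1$ are joined by a path of non-degenerate elements of ${\cal I}$.
\end{lemma}

\begin{proof}
Choose $C^\pm\in{\cal I}$ with $C^-<B_0,B_1<C^+$. On the rectangle $[0,1]\times[-1,1]$ define
\[
\Psi(s,\tau)=(1-|\tau|)\big((1-s)B_0+sB_1\big)+|\tau|C^{\pm}\qquad\text{for }\pm\tau\ge0.
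\]
This family lies in ${\cal I}$ and is strictly increasing in $\tau$.

The derivative of $B\mapsto\gamma_B(q)$ in the direction $K$ is $2\pi\gamma_B(q)J\int_0^q\gamma_B^{\rm T}K\gamma_B\,dt$, so it is onto. By compactness, one finite-dimensional space of directions $K$ suffices for all $\Psi(s,\tau)$. The set $\{M\in\Sp(2m)\mid\dim\ker(M-I)=l\}$ is a submanifold of codimension $l(l+1)/2$ (cf.\ \cite{RoS}), and this is at least $3$ for $l\ge2$. We apply parametric transversality to the two smooth halves of $\Psi$. It gives an arbitrarily small $K\in\cB_q$ such that $\nu(\Psi+K)\le1$ on the whole rectangle.

We take $K$ so small that $\Psi+K$ lies in ${\cal I}$, that $C^-+K<B_0<C^++K$, and that the segments from $B_0$ to $B_0+K$ and from $B_1$ to $B_1+K$ are non-degenerate. For fixed $s$ consider
\[
\{\tau\mid i(\Psi+K)\ge\mu\}\qquad\text{and}\qquad\{\tau\mid(i+\nu)(\Psi+K)\le\mu\}.
\]
By (P1) and (P2) these are relatively open intervals, the first containing $1$ and the second containing $-1$. They cover $[-1,1]$ because $\nu\le1$. So they meet.

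Hence the open subset of the rectangle on which $i=\mu$ and $\nu=0$ meets each vertical segment in a non-empty interval. It is therefore connected. It contains $(0,0)$ and $(1,0)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{long}
Every non-degenerate $B\in\cB_q$ is joined to a hyperbolic element of $\cB_q$ by a path $B_s$ of non-degenerate elements with $\|B_s-B\|<m/q$.
\end{lemma}

\begin{proof}
We enlarge an invariant isotropic subspace step by step, starting from $\{0\}$.

{\it Step 1: reduction.} Let $E$ be an isotropic subspace of dimension $m-k<m$ which is invariant under $\gamma_B(q)$. Put $E_t=\gamma_B(t)E$, and let $P(t)$ be the orthogonal projection onto $W_t=(E_t\oplus JE_t)^\perp$. Then $P\in\cB_q$, and the symplectic complement of $E_t$ is $E_t\oplus W_t$.

Since $P$ vanishes on $E_t$, the systems $B+\lambda P$, $\lambda\in\R$, have the same solutions in $E_t$. They all preserve $E_t\oplus W_t$. Let $N_\lambda$ be the symplectic map which the monodromy of $B+\lambda P$ induces on $(E\oplus W_0)/E$. The multipliers of $B+\lambda P$ are the eigenvalues of $N_\lambda$, those of $\gamma_B(q)|_E$, and the inverses of the latter. So $B+\lambda P$ is non-degenerate if and only if $1$ is not an eigenvalue of $N_\lambda$.

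On the complexified space consider the Hermitian form $\kappa(u,v)=\langle-\I Ju,v\rangle$. It is preserved by \eqref{3.1} and descends to the quotient. Call an eigenvector $v$ {\it neutral} if $\kappa(v,v)=0$. The real and imaginary parts of a neutral eigenvector span a non-zero invariant isotropic subspace.

{\it Step 2.} We claim that there is $\lambda_*$ with $|\lambda_*|\le1/(2q)$ such that $N_{\lambda_*}$ has a neutral eigenvector, and $1$ is not an eigenvalue of $N_\lambda$ for $\lambda$ between $0$ and $\lambda_*$.

We may assume that $N_0$ has no neutral eigenvector. The set of $\lambda$ for which $N_\lambda$ has none is open; let $\Lambda$ be its component containing $0$. For $\lambda\in\Lambda$ the map $N_\lambda$ is semisimple, its eigenvalues lie in $\U\setminus\{\pm1\}$, and $\kappa$ is definite on each eigenspace. Write the eigenvalues on whose eigenspaces $\kappa$ is positive as $e^{\I\theta_1},\dots,e^{\I\theta_k}$, with $0<\theta_1\le\dots\le\theta_k<2\pi$. The other eigenvalues are their conjugates. The functions $\theta_a$ are continuous on $\Lambda$. Moreover $\theta_1+\theta_k\ne2\pi$, since otherwise an eigenspace would be indefinite.

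Let $z,z'$ be complex solutions in $E_t\oplus W_t$ for the parameters $\lambda,\lambda'\in\Lambda$. Suppose that their initial values represent eigenvectors for $e^{\I\theta_a(\lambda)}$ and $e^{\I\theta_a(\lambda')}$. Integrating $\frac d{dt}\kappa(z',z)$ gives
\[
\big(e^{\I(\theta_a(\lambda')-\theta_a(\lambda))}-1\big)\,\kappa(z'(0),z(0))=2\pi\I(\lambda'-\lambda)\int_0^q\langle Pz',z\rangle\,dt.
\]
Let $\lambda'\to\lambda$ along any sequence, and take each $z'(0)$ to be a unit vector in $W_0\otimes\C$. Pass to a subsequence along which these vectors converge, and take the limit as $z(0)$. Then the difference quotients of $\theta_a$ tend to
\[
2\pi\int_0^q|Pz|^2dt\Big/\kappa(z(0),z(0)).
\]
This is at least $2\pi q$, because $\kappa(z(0),z(0))=\kappa(Pz(t),Pz(t))\le|Pz(t)|^2$ for all $t$. Hence $\theta_a(\lambda)-2\pi q\lambda$ is non-decreasing on $\Lambda$.

Suppose that $\theta_1+\theta_k<2\pi$ on $\Lambda$. For $\lambda\ge0$ in $\Lambda$ we then have
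\[
\theta_1(0)+2\pi q\lambda\le\theta_1(\lambda)<\pi,\qquad\theta_k(\lambda)<2\pi-\theta_1(0).
\]
So $\lambda_*=\sup\Lambda\le1/(2q)$, and the eigenvalues stay away from $1$ on $[0,\lambda_*]$. If $\theta_1+\theta_k>2\pi$, the same argument applies with $\lambda\le0$, with $\lambda_*=\inf\Lambda$, and with $2\pi-\theta_k$ in place of $\theta_1$. This proves the claim.

{\it Step 3.} The monodromy of $B+\lambda_*P$ has an invariant isotropic subspace larger than $E$. After at most $m$ repetitions we reach a non-degenerate system $\tilde B$ whose monodromy has an invariant Lagrangian subspace $L$. The path from $B$ to $\tilde B$ has length at most $m/(2q)$.

Let $\Pi(t)$ be the orthogonal projection onto $\gamma_{\tilde B}(t)L$, and put $K=\Pi J-J\Pi\in\cB_q$. Then $JK$ is the identity on $\gamma_{\tilde B}(t)L$. So the multipliers of $\tilde B+\ep K$ are the eigenvalues of $e^{2\pi q\ep}\gamma_{\tilde B}(q)|_L$ and their inverses. This system is hyperbolic for all small $\ep>0$.
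\end{proof}

Lemma \ref{long} is too crude for small $q$. There we use Lemma \ref{connect} together with two explicit families, defined for $\ep>0$ on $\C$ and on $\C^2$ by their quadratic forms:
\begin{align*}
X_{\beta,\ep}(t)w\cdot w&=\beta|w|^2+\ep\,{\rm Re}\big(e^{-4\pi\I\beta t}w^2\big),\\
Y_{\beta,\ep}(t)w\cdot w&=(1+\beta)|w_1|^2+(1-\beta)|w_2|^2+2\ep\,{\rm Re}\big(e^{-4\pi\I t}w_1w_2\big).
\end{align*}
They are within $\ep$ of $\beta I$ and of $\diag(1+\beta,1-\beta)$, respectively.

If $2q\beta\in\Z$, then $X_{\beta,\ep}\in\cB_q$. The substitution $w=e^{2\pi\I\beta t}u$ turns $X_{\beta,\ep}+cI$ into the constant form $c|u|^2+\ep\,{\rm Re}\,u^2$, which is indefinite for $|c|<\ep$. So for $|c|<\ep$ the system $X_{\beta,\ep}+cI$ is hyperbolic, and by (P4) it has index $2q\beta$.

Similarly, the substitution $w_{1,2}=e^{2\pi\I(1\pm\beta)t}u_{1,2}$ turns $Y_{\beta,\ep}$ into $2\ep\,{\rm Re}(u_1u_2)$. The flow of this form has exponents $\pm2\pi\ep$ and commutes with $\diag(e^{\I\phi},e^{-\I\phi})$. So $Y_{\beta,\ep}$ is hyperbolic in $\cB_q$ for every $q$, and it has index $4q$.

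A pair $B^-<B^+$ in $\cB_1$ is called a {\it $Q$-barrier} if the following holds for every $q<Q$: each non-degenerate $B\in\cB_q$ with $B^-<B<B^+$ has the same index as some hyperbolic $B'\in\cB_q$ with $B^-<B'<B^+$. We write $I_+=[1,\frac32]$ and $I_-=[\frac12,1]$.

\begin{lemma}\label{barrier}
Let $Q\ge2$, $d=1/(4Q)$ and $A=\diag(b_1,\dots,b_m)$ on $\C^m$, and fix a sign $\pm$. Call $b_j$ {\rm inner} if it lies in the interior of $I_\pm$, and {\rm outer} if $b_j\notin I_\pm$ and $|b_j-1|<d$. Suppose that every entry is inner or outer. Suppose also that the outer entries $b$ can be matched injectively with inner entries $b'$ so that $|b'-1|>|b-1|$. Then there is a $Q$-barrier with $B^-<A<B^+$ such that all eigenvalues of $B^-(t)$ and $B^+(t)$ are within $1/Q$ of $I_\pm$.
\end{lemma}

\begin{proof}
We treat $I_-$. The proof for $I_+$ is the same after reflecting all numbers about $1$ and reversing all inequalities.

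Split $\C^m$ into blocks: one copy of $\C$ for each unmatched entry, and one copy of $\C^2$ for each matched pair. On each block we construct hyperbolic systems $B^-<A<B^+$ with the following property. For $q<Q$, every integer from $i(B^-)$ to $i(B^+)$, both computed in $\cB_q$, is the index of a hyperbolic element of $\cB_q$ strictly between $B^-$ and $B^+$. By (P1) and (P2), the direct sums then form a $Q$-barrier. The top index is always attained by $B^+-\ep'I$ with $\ep'>0$ small, so only the other indices need attention. Below, $\ep>0$ is sufficiently small.

For an unmatched entry $b\in(\frac12,1)$ take $B^-=X_{1/2,\ep}$ and $B^+=X_{1,\ep}$. Their indices are $q$ and $2q$. An integer $\mu\in[q,2q-1]$ is attained by
\[
Z_\mu=X_{\mu/(2q),\,\ep}+\tfrac\ep2I.
\]

For a matched pair $(b,b')$ choose $\beta$ with $b-1<\beta<\min\{d,1-b'\}$. Take $B^-=X_{1/2,\ep}\oplus X_{1/2,\ep}$ and $B^+=Y_{\beta,\ep}$. Their indices are $2q$ and $4q$. An integer in $[2q,4q-1]$ can be written as $\mu_1+\mu_2$ with $q\le\mu_1\le2q$ and $q\le\mu_2\le2q-1$. The system $Z_{\mu_1}\oplus Z_{\mu_2}$ has this index and is greater than $B^-$. It is less than $B^+$, because $\mu_1/(2q)<1+\beta$ and $\mu_2/(2q)\le1-1/(2q)<1-\beta$.
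\end{proof}

\section{Removing non-hyperbolic periodic orbits}

In this section $A=\diag(b_1,\dots,b_m)$ has irrational entries. Let $\cF(A)$ be the set of functions $F\in C^2(S^1\times\R^{2m})$ such that $F(t,w)=\frac12Aw\cdot w$ for $|w|\ge1$. We study the system
\begin{equation}\label{4.1}
\dot w=2\pi J\nabla F(t,w).
\end{equation}
The symbols $\nabla$ and $D^2$ denote derivatives in $w$, whereas $C^k$-norms involve both $t$ and $w$.

A {\it periodic orbit} is a solution with an integer period, taken up to integer shifts of time. Its minimal period is its least positive integer period. All periodic orbits lie in $\{|w|<1\}$, since the spheres of radius at least $1$ are invariant and rotate irrationally. If $x$ has minimal period $q$, then $t\mapsto(t,x(t))$ embeds $\R/q\Z$ in $S^1\times\R^{2m}$. The multipliers of $x$ are those of $D^2F(t,x(t))$ over one minimal period.

Let $\cP_N(F)$ be the set of periodic orbits of minimal period less than $N$. We call $F$ {\it $N$-regular} if it is smooth, $\cP_N(F)$ is finite, and no orbit in $\cP_N(F)$ has a root of unity as a multiplier.

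\begin{lemma}\label{surgery}
Let $F\in\cF(A)$ be smooth with $\cP_N(F)$ finite, and let $x\in\cP_N(F)$ have minimal period $q$. Let $B_s$, $0\le s\le1$, be a smooth path in $\cB_q$ with $B_0(t)=D^2F(t,x(t))$. Suppose that each $B_s$ is non-degenerate in $\cB_{q'}$ for every multiple $q'<N$ of $q$. Then for small $\rho>0$ there is a smooth function $G$, supported in the tube $V_\rho=\{(t,x(t)+u)\mid|u|\le\rho\}$, such that $\tilde F=F+G\in\cF(A)$ has the following properties.
\begin{itemize}
\item[(i)] $\cP_N(\tilde F)=\cP_N(F)$, and $D^2\tilde F(t,x(t))=B_1(t)$.
\item[(ii)] At each point of $V_\rho$ we have $D^2\tilde F(t,x(t)+u)=B_s(t)+O(\rho)$ for some $s$.
\item[(iii)] $\|G\|_{C^1}=O(\rho)$ and $\|G\|_{C^2}\le(1+\|\dot x\|_{C^0})^2\max_s\|B_s-B_0\|+O(\rho)$.
\end{itemize}
The implied constants do not depend on $\rho$.
\end{lemma}

\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
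\[
\sigma(a)=\chi\big(\rho\log(\rho/a)\big),\qquad a>0.
\]
Then $\sigma=1$ near $0$, $\sigma=0$ on $[\rho,\infty)$, and $|a\sigma'(a)|+|a^2\sigma''(a)|=O(\rho)$. On a fixed embedded tube around $x$ define
\[
G(t,x(t)+u)=g(t,u)=\tfrac12\big(B_{\sigma(|u|)}(t)-B_0(t)\big)u\cdot u,
\]
and extend $G$ by zero. Differentiation gives
\[
g_u=(B_{\sigma(|u|)}-B_0)u+O(\rho|u|),\qquad g_{uu}=B_{\sigma(|u|)}-B_0+O(\rho),
\]
while $g$, $g_t$, $g_{tt}$ and $g_{tu}$ are $O(\rho)$. By the chain rule this proves (ii) and (iii). Clearly $x$ is an orbit of $\tilde F$ with Hessian $B_1$.

For small $\rho$ the other orbits in $\cP_N(F)$ miss $V_\rho$. It remains to exclude an orbit $\tilde x\ne x$ of $\tilde F$, of period $q'<N$, which meets $V_\rho$. After an integer shift of time we can write $\tilde x=x+u$ with $0<|u(t_0)|\le\rho$. Since $D^2\tilde F$ is bounded independently of $\rho$, so is $\frac d{dt}\log|u|$. Thus on $[t_0,t_0+q']$ we have
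\[
|u(t)|=O(|u(t_0)|),\qquad\sigma(|u(t)|)=s+O(\rho),\quad\text{where }s=\sigma(|u(t_0)|).
\]

If $q$ does not divide $q'$, then $|x(t+q')-x(t)|$ has a positive lower bound. This contradicts $\tilde x(t_0+q')=\tilde x(t_0)$ when $\rho$ is small.

If $q$ divides $q'$, then $u(t_0+q')=u(t_0)$, and on the same interval
\[
\dot u=2\pi JB_s(t)u+O(\rho|u(t_0)|).
\]
Hence $(M-I)u(t_0)=O(\rho|u(t_0)|)$, where $M$ is the monodromy of $B_s$ from $t_0$ to $t_0+q'$. By hypothesis and compactness, $(M-I)^{-1}$ is bounded uniformly in $s$ and $t_0$. This is again a contradiction when $\rho$ is small.
\end{proof}

\begin{lemma}\label{step}
Let $F\in\cF(A)$ be $N$-regular and let $\eta>0$. Then there is a $2N$-regular $F'\in\cF(A)$ with the following properties.
\begin{itemize}
\item[(i)] $\cP_N(F')=\cP_N(F)$, and $F'=F$ near these orbits. All other orbits in $\cP_{2N}(F')$ are hyperbolic.
\item[(ii)] $\|F'-F\|_{C^1}<\eta$.
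\item[(iii)] $\|D^2F'-D^2F\|\le m/N$ and $\|F'-F\|_{C^2}\le C/N$, where $C$ depends only on $m$ and on an upper bound for $|\nabla F|$ on $\{|w|\le1\}$.
\end{itemize}
If $B^\pm$ is a $2N$-barrier with $B^-<D^2F<B^+$, then instead of (iii) we may require $B^-<D^2F'<B^+$.
\end{lemma}

\begin{proof}
We first make the orbits of minimal period $q\in[N,2N)$ non-degenerate, by the usual Kupka--Smale argument. Every proper divisor of such a $q$ is less than $N$, and all iterates of the orbits in $\cP_N(F)$ are non-degenerate. Hence the orbits of minimal period $q$ form a compact set, disjoint from the orbits in $\cP_N(F)$. Consider a $C^2$-small perturbation which vanishes on a fixed neighborhood of the latter. For the same reason, each of its orbits of period less than $2N$ either belongs to $\cP_N(F)$ or is close to an orbit of $F$ with the same minimal period $q\in[N,2N)$.

An orbit of minimal period $q$ passes only once through a short piece of its graph. So perturbations supported near that piece move its end point, to first order, in every direction. By compactness there are finitely many smooth functions $h_l$, supported in $\{|w|<1\}$ and away from the orbits in $\cP_N(F)$, with the following property. If $\phi_c^q$ is the time-$q$ map of $F+\sum c_lh_l$, then for small $c$ the map $(w,c)\mapsto\phi_c^q(w)-w$ is a submersion at all zeros of minimal period $q\in[N,2N)$. By Sard's theorem these orbits are all non-degenerate for some arbitrarily small $c$. They are then finite in number.

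Next let $x$ be one of these orbits, of minimal period $q$, and let $B_0$ be the Hessian along $x$. Join $B_0$ to a hyperbolic system by the path of Lemma \ref{long}. In the presence of a barrier, use instead the definition of a barrier and Lemma \ref{connect}; this gives a path strictly between $B^-$ and $B^+$. The only multiple of $q$ which is less than $2N$ is $q$ itself. So Lemma \ref{surgery} applies, with $2N$ in place of $N$.

We apply it to the finitely many orbits in turn, in thin disjoint tubes which avoid the orbits in $\cP_N(F)$. This gives (i) and (ii). Since the tubes are disjoint, the sizes of the perturbations do not add up. Thus (iii) follows from Lemma \ref{surgery}, the strict bound $\|B_s-B_0\|<m/N$, and $|\dot x|=2\pi|\nabla F|$. The barrier alternative follows from Lemma \ref{surgery}(ii), because strict inequalities on a compact set survive small errors.
\end{proof}

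\begin{proposition}\label{limit}
Let $F\in\cF(A)$ be $Q$-regular. Then there is $F_\infty\in\cF(A)$ with $\|D^2F_\infty-D^2F\|\le2m/Q$ which has the following property. The orbits in $\cP_Q(F)$ are orbits of $F_\infty$ with the same multipliers, and all other periodic orbits of $F_\infty$ are hyperbolic.
\end{proposition}

\begin{proof}
Put $N_l=2^lQ$ and $F_0=F$. Suppose that the $N_l$-regular function $F_l$ has been constructed. By compactness and Gronwall's inequality there is $\zeta_l\in(0,1)$ with the following property. If $\tilde F\in\cF(A)$ satisfies $\|\tilde F-F_l\|_{C^1}\le\zeta_l$ and $q<N_l$, then every fixed point of the time-$q$ map of $\tilde F$ lies within $2^{-l}$ of a fixed point of the time-$q$ map of $F_l$. Define $F_{l+1}$ by Lemma \ref{step}(i)--(iii), with $N=N_l$ and $\eta=2^{-l-1}\min\{\zeta_0,\dots,\zeta_l\}$.

The gradients $\nabla F_l$ are uniformly bounded on $\{|w|\le1\}$. So $\|F_{l+1}-F_l\|_{C^2}\le C/N_l$ with $C$ independent of $l$. Hence $F_l$ converges in $C^2$ to some $F_\infty\in\cF(A)$, and
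\[
\|D^2F_\infty-D^2F\|\le\sum_l\frac m{N_l}=\frac{2m}Q,\qquad\|F_\infty-F_l\|_{C^1}\le\zeta_l\quad\text{for all }l.
\]
Along an orbit in $\cP_{N_l}(F_l)$ the $2$-jet of the Hamiltonian is never changed after stage $l$. So this orbit is an orbit of $F_\infty$ with the same multipliers.

Conversely, fix $q$. The fixed points of the time-$q$ map of $F_l$ form a finite set which is the same for all $l$ with $N_l>q$. A fixed point of the time-$q$ map of $F_\infty$ lies within $2^{-l}$ of this set for all such $l$, and so belongs to it. Thus $F_\infty$ has no further periodic orbits.
\end{proof}

\begin{proposition}\label{plug}
Let $Q\ge2$ be a power of $2$, and put $d=1/(4Q)$ and $\vartheta=(2m+1)/Q$.
\begin{itemize}
\item[(a)] Suppose that $|b_j-1|<d$ for all $j$, and that $l_+$ entries are greater than $1$ and $l_-$ entries are less than $1$. Then there is $F\in\cF(A)$ with $\|D^2F-I\|\le\vartheta$ such that $w=0$ is a periodic orbit with exactly $2|l_+-l_-|$ multipliers on $\U$, and all other periodic orbits are hyperbolic.
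\item[(b)] Suppose that $A$ satisfies the hypotheses of Lemma \ref{barrier} for $I_\pm$. Then there is $F\in\cF(A)$ such that all eigenvalues of $D^2F$ are within $\vartheta$ of $I_\pm$, and all periodic orbits are hyperbolic.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases we start from $F_A=\frac12Aw\cdot w$, whose only periodic orbit is $w=0$.

(a) Choose $\min\{l_+,l_-\}$ entries of $A$ above $1$ and equally many below $1$. Replace each of them by $X_{1,d/2}$, and call the result $B_1\in\cB_1$. By (P3), each pair of replaced entries contributed $3+1$ to the index, and it now contributes $2+2$. So $i(B_1)=i(A)$. The system $B_1$ has exactly $2|l_+-l_-|$ multipliers on $\U$, and none is a root of unity. Lemma \ref{connect} joins $A$ to $B_1$ by a non-degenerate path in $\cB_1$ with $\|B_s-I\|<d$.

Suppose that a non-zero solution of \eqref{3.1} for $B_s$ satisfies $z(1)=e^{2\pi\I\phi}z(0)$ with $1/Q\le\phi\le1-1/Q$. Then
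\[
\Big(-\frac1{2\pi}J\frac d{dt}-1\Big)z=(B_s-I)z.
\]
With this boundary condition the self-adjoint operator on the left has spectrum $\pm\phi+\Z$. So $1/Q\le d$, which is false. Therefore each $B_s$ is non-degenerate in $\cB_q$ for all $q<Q$.

Lemma \ref{surgery} with $N=Q$ now gives a $Q$-regular function whose Hessian is within $d$ of $I$. Its only orbit of period less than $Q$ is $w=0$, and the Hessian along this orbit is $B_1$. Apply Proposition \ref{limit}.

(b) The function $F_A$ is $1$-regular, since $\cP_1$ is empty. Take the barrier of Lemma \ref{barrier}, and apply the barrier form of Lemma \ref{step} for $N=1,2,4,\dots,Q/2$. The result is a $Q$-regular function whose Hessian lies between $B^-$ and $B^+$, and whose orbits of minimal period less than $Q$ are all hyperbolic. Apply Proposition \ref{limit}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
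{\it Step 1: strict pinching.} Let $R/r<\sqrt2$. For $1\le k\le n$ let $(T_k,y_k)$ correspond to the critical point given by Proposition \ref{EH}. By \eqref{2.1}, the path $\gamma_{y_k}$ satisfies
\[
i_1\le n+2k-2,\qquad i_1+\nu_1\ge n+2k.
\]
It is the fundamental solution of \eqref{3.1} with $T=T_k$ and $B=H''(y_k)/(2\pi)$. By \eqref{1.2} and \eqref{2.2},
\[
(r^2/R^2)I\le TB\le(R^2/r^2)I.
\]
In particular $TB>\frac12I$. By (P1)--(P3) we get $i_{-1}\ge2n$, and Lemma \ref{height} gives
\begin{equation}\label{5.1}
e(y_k)\ge2(n+2-2k)=2+2(n+1-2k).
\end{equation}
The same lemma shows that $y_1$ is strictly elliptic. For $k=1$ we used only $i(u)=0$, so this conclusion holds for every minimizer of $\Phi$.

If $R/r<\sqrt{3/2}$, then also $TB<\frac32I$. Hence $i_{-1}+\nu_{-1}\le2n$, and Lemma \ref{height} gives
\begin{equation}\label{5.2}
e(y_k)\ge2(2k-n)=2+2(2k-n-1).
\end{equation}
It also shows that $y_n$ is strictly elliptic.

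{\it Step 2: the borderline ratios.} Let $R/r$ be $\sqrt2$ or $\sqrt{3/2}$. For $0<\ep<1$ the level set $\{(1-\ep)H+\ep r^{-2}|x|^2=1\}$ is pinched with a strictly smaller ratio. Apply Step 1 to it and let $\ep\to0$. Along a subsequence the closed characteristics and their monodromies converge, and the actions tend to $T_k(\Sigma)$. The number of eigenvalues on $\U$ cannot decrease in the limit. So \eqref{5.1} holds for $R/r\le\sqrt2$, and \eqref{5.2} holds for $R/r\le\sqrt{3/2}$. This proves \eqref{1.3}.

{\it Step 3: distinctness.} Suppose that there are only finitely many non-hyperbolic closed characteristics. Then $T_1<\dots<T_n$ by Lemma \ref{LS}. By \eqref{2.2} we have $T_k<2\pi r^2$ for $k<n$, and also for $k=n$ if $R/r\le\sqrt{3/2}$. So $y_1,\dots,y_{n_*}$ are prime and have different actions. Hence they are geometrically distinct.

Finally let $R/r\le\sqrt{3/2}$, with no finiteness assumption. If $T_1<T_n$, then the prime elliptic closed characteristics $y_1$ and $y_n$ are distinct. If $T_1=T_n$, then by Lemma \ref{LS} infinitely many closed characteristics minimize $\Phi$. All of them are strictly elliptic by Step 1.
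\end{proof}

For Theorem \ref{T3} we insert the Hamiltonians of Proposition \ref{plug} into an ellipsoid. Let $m=n-1$, and let $a_1>\dots>a_n>0$ have pairwise irrational ratios. Put
\[
A_k=\diag(a_j/a_k)_{j\ne k}.
\]

\begin{lemma}\label{insert}
Let $F_k\in\cF(A_k)$ for $1\le k\le n$. Suppose that $[a,b]\subset(0,\infty)$ contains all $a_k$ and all eigenvalues of the matrices $a_kD^2F_k(t,w)$. Then for every $\eta\in(0,a)$ there is $\Sigma\in\cH(2n)$ with
\[
(a-\eta)I\le\tfrac12H''\le(b+\eta)I
\]
whose prime closed characteristics correspond bijectively to the periodic orbits of $F_1,\dots,F_n$. The Floquet multipliers are $1,1$ and the multipliers of the corresponding orbit.
\end{lemma}

\begin{proof}
Let $H_0=\sum a_j|z_j|^2$, and work in the shell $\{\frac12<H_0<2\}$. For a given $k$ write $z_k=|z_k|e^{2\pi\I t}$ and $w=(z_j)_{j\ne k}$, and let $U_k$ be the part of the shell where $|w|\le\ep$. For small $\ep$ the sets $U_k$ are disjoint, and $z_k$ is bounded away from $0$ on $U_k$. Define
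\[
K=a_k\big(|z_k|^2+2\ep^2F_k(t,w/\ep)\big)\ \text{ on }U_k,\qquad K=H_0\ \text{ elsewhere}.
\]
Then $K$ is $C^2$. On $U_k$ we have, as $\ep\to0$,
\begin{equation}\label{5.3}
K=H_0+O(\ep^2),\qquad K'=H_0'+O(\ep),\qquad K''=2a_k\big(I_2\oplus D^2F_k(t,w/\ep)\big)+O(\ep).
\end{equation}
Indeed, each derivative of $\ep^2F_k(t,w/\ep)$ of order at most two which involves $t$ is $O(\ep)$. Thus $\Sigma=\{K=1\}$ is a star-shaped $C^2$ hypersurface. Let $H$ be the square of its gauge function.

Let $x\in\Sigma\cap U_k$. Since $|w|\le\ep$, formula \eqref{5.3} gives
\[
K'(x)\cdot x=2+O(\ep),\qquad K''(x)x=K'(x)+O(\ep).
\]
The functions $H$ and $K$ share the level set $\Sigma$, and $H'(x)\cdot x=2$. So $H'(x)=cK'(x)$ with $c=1+O(\ep)$, and $H''(x)=cK''(x)$ as quadratic forms on $T_x\Sigma$. By homogeneity $H''(x)x=H'(x)$. Using the splitting $\R^{2n}=T_x\Sigma\oplus\R x$ we conclude that $H''(x)=K''(x)+O(\ep)$. At the other points of $\Sigma$ we have $H''=H_0''$. This proves the Hessian bounds for small $\ep$. In particular $H$ is strictly convex and $\Sigma\in\cH(2n)$.

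On $\Sigma$ the flow of $K$ is a reparametrization of the flow of $H$. In $U_k$ it turns $z_k$ with angular velocity $2a_k$. Taking $t$ as the new time, we find that $w/\ep$ solves \eqref{4.1} for $F_k$. So $\Sigma\cap U_k$ is invariant, and the return map to $\{t=0\}$ is conjugate, by scaling, to the time-one map of $F_k$ on $\{|w|\le1\}$.

On the rest of $\Sigma$ the flow is that of the ellipsoid $\{H_0=1\}$. Every point there has at least two non-zero coordinates. Since the ratios $a_j/a_k$ are irrational, no orbit there is closed.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Let $Q$ be a large power of $2$ and let $d=1/(4Q)$. We choose the numbers $a_k$, always with pairwise irrational ratios. We then choose the $F_k$ by Proposition \ref{plug} and apply Lemma \ref{insert} with $\eta=1/Q$. The matrix $A_k$ has $k-1$ entries above $1$ and $n-k$ entries below $1$.

(i) Take $a_k=1+\delta_k$, where $0<\delta_k<d$ and $\delta_k>2\delta_{k+1}$. All entries of each $A_k$ are within $d$ of $1$. Use Proposition \ref{plug}(a) for every $k$. The orbit $w=0$ of $F_k$ gives a closed characteristic $y_k$ with $e(y_k)=2+2|n+1-2k|$, and all others are hyperbolic. We have $\frac12H''=I+O(1/Q)$, so $R/r\to1$ as $Q\to\infty$.

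(ii) Take the same $a_k$. For $k\le(n+1)/2$ use Proposition \ref{plug}(a). If $n$ is odd, then for $k=(n+1)/2$ all orbits of $F_k$ are hyperbolic.

For $k>(n+1)/2$ use Proposition \ref{plug}(b) with $I_+$. There are $k-1$ inner entries and $n-k<k-1$ outer entries. Any injective matching is admissible, because
\[
\delta_{j'}-\delta_k>\delta_k>\delta_k-\delta_j\qquad\text{for }j'<k<j.
\]
So the only non-hyperbolic closed characteristics are $y_1,\dots,y_{[n/2]}$. The eigenvalues of $\frac12H''$ are within $O(1/Q)$ of $[1,\frac32]$. Thus $R/r<\delta$ for large $Q$.

(iii) Put $p=[\frac n2]$, and take
\[
a_1,\dots,a_p\in(1,\,1+d),\qquad a_{p+1},\dots,a_n\in\big(\tfrac23(1+d),\,\tfrac23(1+d)^2\big).
\]
Ratios within one group are within $d$ of $1$. For $j\le p<k$ the ratio $a_j/a_k$ is less than $\frac32$ and within $O(d)$ of it.

For $k\le p$ use Proposition \ref{plug}(b) with $I_-$. The outer entries are those with $j<k$. We match them with the entries with $j>p$, which are close to $\frac23$. This is possible since $k-1\le n-p$.

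For $k>p$ use Proposition \ref{plug}(b) with $I_+$. The outer entries are those with $j>k$. We match them with the entries with $j\le p$, which are close to $\frac32$. This is possible since $n-k\le n-p-1\le p$.

All closed characteristics on the resulting $\Sigma$ are hyperbolic. The eigenvalues of $\frac12H''$ are within $O(1/Q)$ of
\[
I_-\cup\tfrac23I_+=[\tfrac12,1].
\]
Thus $R/r<\delta$ for large $Q$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
The right side of \eqref{1.3} equals $2n$ exactly for $k=1$ and $k=n$, and it exceeds $2$ unless $k=(n+1)/2$. So Theorem \ref{T2} gives the lower bounds, and the three examples of Theorem \ref{T3} attain them.
\end{proof}

\begin{remark}\label{R}
If the iteration in Proposition \ref{limit} is stopped at stage $l$, the functions $F_k$ are smooth and satisfy the same Hessian bounds. Their orbits of minimal period less than $2^lQ$ are those of the limit, with the same multipliers. In Lemma \ref{insert}, an orbit of $F_k$ of period $q$ gives a closed characteristic of action $(1+O(\ep))\pi q/a_k$. Hence, for every $L>0$, Theorem \ref{T3} holds with a $C^\infty$ hypersurface if its conclusions are restricted to closed characteristics of action at most $L$. In the smooth class, therefore, the lower bounds of Theorem \ref{T1} cannot be improved by means of closed characteristics whose action is bounded in terms of $n$, $r$ and $R$.
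\end{remark}

\end{document}
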